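\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ee}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\cM}{\mathcal M}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}

\title{The scaling limit of balanced spanning tree partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Divide a lattice approximation of a planar domain into $k$ connected districts of exactly prescribed sizes, with probability proportional to the product of the numbers of spanning trees of the districts. We prove that this random partition has a scaling limit for every $k$. The district boundaries converge together with their lengths, which become $5/4$-dimensional Minkowski contents. The limit is a conformally invariant measure built from SLE$_2$, conditioned on the areas of the districts.
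\end{abstract}

\section{Introduction and main results}

\subsection{Introduction}

The spanning tree distribution gives a partition of a graph into connected sets $V_1,\dots,V_k$ the weight $\prod_i\tau(V_i)$, where $\tau$ counts spanning trees. Conditioned on the $V_i$ having equal sizes, it is a standard reference distribution for political districting plans \cite{DDS,CLLV}. Plans are commonly compared by their number of cut edges. In this paper we determine what a sample, and its number of cut edges, look like on a fine grid.

The weights are known to penalize long boundaries \cite{PT,Ta}. Cannon, Pegden and Tucker-Foltz \cite{CPT} showed that exact balance has at least polynomially small probability on the grid, as conjectured in \cite{CLLV}, and that a uniform spanning tree (UST) can be cut near any given shape with probability bounded below. Without a constraint on sizes, forests with two components were studied in \cite{KKW}, and the associated measure on loops has a scaling limit \cite{BD,KK}. The whole-plane UST converges with its lengths \cite{HS}, and continuum trees are cut according to length in \cite{BDW}. To our knowledge no scaling limit has been obtained under exact balance, even for $k=2$. The conditioning is singular, since it fixes the last digit of a quantity of the order of the volume.

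Our approach follows Lawler and Viklund \cite{LV2}. They carried the convergence of loop-erased random walk (LERW) in the natural parametrization from the chordal to the radial case by reweighting a coupling, and they treated separately the region where the Radon--Nikodym derivative degenerates. We transport their radial theorem in the same way, first to the free UST, then to forests, and finally to forests with prescribed sizes. For the last step we show that conditioning on the sizes changes the law inside a small square by a uniformly integrable density. This comes from a Fourier estimate based on conditional independence, a method for local limit theorems that goes back to \cite{DT}.

\subsection{Notation}

Fix $k\ge2$ and a Jordan domain $D$ with piecewise analytic boundary. A \emph{cell} is a closed unit square with corners in $\Z^2$. Join two cells of $n\overline D$ when they share a side, and let $G=G_n$ be the component containing $nz_0$, for a fixed $z_0\in D$. Let $N$ be the number of its cells and $D_n$ the interior of their union. If $D$ is the unit square, $G$ is the $n\times n$ grid.

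The shared sides are the edges of the dual graph $G^*$, in which $\partial D_n$ is wired. For $F\subset G$, let $F^*$ be the set of dual edges not crossed by $F$. We write $T$ for the UST of $G$, so that $T^*$ is the UST of $G^*$. Edges are located at their midpoints.

A \emph{labelled forest} $F$ is a spanning forest of $G$ with $k$ numbered trees. Their sets of cells $V_1,\dots,V_k$ are the \emph{districts}, and $A=(|V_1|,\dots,|V_k|)$. Let $\nu_n$ give mass $1/\tau(G)$ to each labelled forest, and put
\[
\nu_n^a=\nu_n(\,\cdot\mid A=a).
\]
Under $\nu_n^a$ the districts have the spanning tree distribution with sizes $a$.

Let $\Gamma$ be the set of dual edges between different districts. Let $\mu_{ij}$ put mass $n^{-5/4}$ at $e/n$ for each dual edge $e$ between $V_i$ and $V_j$. The \emph{state} of $F$ is
\[
X=\big((1_{V_i/n})_i,\ \Gamma/n,\ (\mu_{ij})_{i<j}\big).
\]
For the three entries we use $L^1(D)$, local Hausdorff convergence in $D$, and weak convergence of measures on $\overline D$. We keep the letters $V_i,\Gamma,\mu_{ij}$ for a general state. Write $x(X)$ for the vector of fractions of the area of $D$ occupied by the districts, $\Sigma=\{x\in(0,1)^k:\sum x_i=1\}$, and $dx=dx_1\cdots dx_{k-1}$. A \emph{cutoff} is a continuous function $\psi\ge0$ on $[0,1]^k$ that vanishes when $\min_i x_i$ is small.

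For continuous $g\ge0$, let
\[
\kappa_g(X)=\sum_{\mathcal S}\prod_{ij\in\mathcal S}\mu_{ij}(g),
\]
the sum being over spanning trees of the complete graph on $\{1,\dots,k\}$. On the lattice, $\kappa_g$ counts the ways of completing $F$ to a spanning tree, with weight $n^{-5/4}g(e/n)$ for each added edge $e$.

The \emph{content} $\cM_J$ of a closed set $J$ is the vague limit of $\ee^{-3/4}1\{\dist(z,J)<\ee\}\,dz$ as $\ee\to0$, where this exists. Finally, $c_*$ is the lattice constant of \cite{LV2}.

\subsection{Statements}

\begin{thm}\label{main}
There is a measure $\nu_D$ on states, carried by $\{x(X)\in\Sigma\}$, with the following properties.
\begin{enumerate}[(a)]
\item For every cutoff $\psi$, the finite measures $\psi(x(X))\nu_n$ converge weakly to $\psi(x(X))\nu_D$.
\item For $\nu_D$-almost every state, the $V_i$ are disjoint open sets with union $D\setminus\Gamma$, and $\Gamma$ is locally contained in finitely many simple arcs. The measure $\mu_{ij}$ does not charge $\partial D$, and in $D$ it equals $c_*\cM_{\partial V_i\cap\partial V_j}$.
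\item If $f:D\to\tilde D$ is a conformal map onto another such domain, then $f$ maps the distribution of $(V_1,\dots,V_k)$ under $\nu_D$ to its distribution under $\nu_{\tilde D}$.
\item There are a smooth function $\rho>0$ on $\Sigma$ and probability measures $\nu_D^x$, weakly continuous in $x$, with $\nu_D=\int_\Sigma\nu_D^x\,\rho(x)\,dx$ and $x(X)=x$ almost surely under $\nu_D^x$. If $a_n$ are integer vectors with sum $N$ and $a_n/N\to x\in\Sigma$, then
\[
\nu_n^{a_n}\longrightarrow\nu_D^x\quad\text{weakly},\qquad N^{k-1}\nu_n\{A=a_n\}\longrightarrow\rho(x).
\]
Under $\nu_n^{a_n}$, the variable $n^{-5/4}|\Gamma|$ converges in law and with all moments.
\end{enumerate}
\end{thm}

The recombination algorithm \cite{DDS} makes its proposals by cutting a UST into equal parts. The exact success probability of this step is raised as an open point in \cite{CPPT}. It follows from the theorem by one more reweighting.

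\begin{cor}\label{cor}
Let $n\to\infty$ with $k\mid N$, and let $x=(1/k,\dots,1/k)$. Given that $T$ can be cut into $k$ trees of equal size, the resulting randomly labelled partition converges in law to $\kappa_1\nu_D^x/\nu_D^x(\kappa_1)$. The probability of this event is asymptotic to
\[
\frac{\rho(x)\,\nu_D^x(\kappa_1)}{k!\,\operatorname{area}(D)^{5(k-1)/8}}\;N^{-3(k-1)/8}.
\]
\end{cor}

\begin{rem}
The measure $\nu_D$ is specified in terms of the SLE$_2$ branches of the continuum tree by \eqref{splits} and \eqref{moments} below. We do not obtain a closed formula for $\rho$ or a rate of convergence.
\end{rem}

The theorem is deduced in Section~\ref{s:main} from three propositions. The first handles the conditioning.

\begin{prop}\label{fourier}
For each $\ee>0$ there are $\theta>0$ and, for large $n$, sets of labelled forests $H\supset\{\min_iA_i\ge\ee N\}$ with the following property. Let $\Lambda$ be a square of side at most $\theta n$, let $\cB$ be a set of edge configurations in $\Lambda$, and let $\cL$ be an event prescribing the labels of at most $p$ cells. Then for $t\in[-\pi,\pi]^{k-1}\times\{0\}$,
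\[
\big|\nu_n\big(e^{it\cdot A};\,H,\ \cL,\ F|_\Lambda\in\cB\big)\big|\le C\,\Prob\{T|_\Lambda\in\cB\}^{1/2}\,e^{-cn\sqrt{|t|}},
\]
where $c,C$ depend only on $D,k,\ee,p$.
\end{prop}

The second says that local absolute continuity is enough to make length a function of shape. Let $\omega_n$ be random sets of primal edges such that, for every sufficiently small square $\Lambda\subset D$,
\begin{equation}\label{ac}
\Prob\{\omega_n|_{n\Lambda}\in\cB\}\le C\,\Prob\{T|_{n\Lambda}\in\cB\}^{1/2}\quad\text{for all }\cB.
\end{equation}
We also allow dual edges, with $T^*$ in place of $T$. Let $\Gamma_n\subset\omega_n$, and let $\Pi_n$ be deterministic compact sets, possibly empty, with $\Pi_n/n\to\Pi$. Let $h_n:D_n\setminus(\Gamma_n\cup\Pi_n)\to\{1,\dots,k\}$ be a locally constant colouring that differs on the two sides of each edge of $\Gamma_n$ off $\Pi_n$. Define $\mu^n_{ij}$ from these colours as before, and fix a countable dense set $\cQ\subset D\setminus\Pi$.

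\begin{prop}\label{coupling}
Suppose that $\big((h_n(nw))_{w\in\cQ},\Gamma_n/n,(\mu_{ij}^n)\big)$ converges in law to $(h,\Gamma,(\mu_{ij}))$, and put $J_{ij}=\overline{\{h=i\}}\cap\overline{\{h=j\}}$. Then almost surely the following hold in $D\setminus\Pi$.
\begin{enumerate}[(i)]
\item The set $\Gamma$ equals $\bigcup_{i<j}J_{ij}$, misses $\cQ$, and is locally contained in finitely many simple arcs of zero area.
\item We have $\mu_{ij}=c_*\cM_{J_{ij}}$, and the support of this measure contains all but countably many points of $J_{ij}$.
\end{enumerate}
\end{prop}

The third identifies the limit.

\begin{prop}\label{labels}
Let $g\ge0$ be continuous with compact support in $D$. Let $z_1,\dots,z_p\in D$ be distinct, and let $\ell_1,\dots,\ell_p$ be labels among which each of $1,\dots,k$ occurs. Then
\[
\nu_n\big(\kappa_g;\ nz_s\in V_{\ell_s}\text{ for all }s\big)
\]
is bounded uniformly in $n$ and the points, and converges to a limit $m_D(g;z,\ell)$. If $f:D\to\tilde D$ is conformal, then
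\[
m_{\tilde D}(\tilde g;f(z),\ell)=m_D\big((\tilde g\circ f)|f'|^{5/4};z,\ell\big).
\]
\end{prop}

\section{Comparing boundary conditions}

\subsection{Wired trees and loop-erased walks}

We collect the results that we quote. Consider the wired UST in a lattice approximation of $D$, scaled by $1/n$, and a dense sequence of distinct points $w^1,w^2,\dots$. Run Wilson's algorithm from the nearest vertices. Let $\alpha_n^i$ be the $i$th path added, $\cT_n^p$ the union of the first $p$ paths, and $\beta_n^i$ the whole branch from $w^i$ to the boundary.

\begin{enumerate}[(K1)]
\item The $\alpha_n^i$ converge jointly in law, modulo parametrization, to a conformally invariant limit. Each $\alpha^i$ is a simple curve that meets $\partial D\cup\cT^{i-1}$ only at its last point. Each $\beta^i$ is a reversed radial SLE$_2$. In particular it has zero area, contains no line segment, and misses any given point other than $w^i$. See \cite{S,LSW,BLR}.

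\item Let $D$ be a disc and $\xi>0$. There is $p$ such that for large $n$, with probability at least $1-\xi$, every component of the tree minus $\cT_n^p$ and the boundary has diameter at most $\xi$. This is Schramm's finiteness theorem \cite{S,BLR}.

\item In a disc, $n^{-5/4}$ times the counting measure on $\beta_n^i$ converges vaguely, jointly with the curve, to $c_*\cM_{\beta^i}$. The limit has no atoms and charges every subarc. This is \cite[Theorem 1.1]{LV2} averaged over the exit point; see also \cite{LR}. (There the walk starts at the origin. Moving the origin changes the lattice domain by $O(1)$ steps, so with high probability it changes the branch only near its end.)

\item Run a LERW from $u$ until it leaves a finite simply connected set containing $B(u,4r)$. An independent simple random walk from a neighbour of $u$ leaves $B(u,r)$ before hitting it with probability at most $Cr^{-3/4}$. See the two-point estimates of \cite{LV1} and the proof of \cite[Lemma 3.5]{LV2}.

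\item Let $K\subset\Z^2$ avoid the open disc of radius $s$ about $(s,0)$, with $s$ large. Condition a simple random walk from $0$ to reach distance $s$ without hitting $K$ at a positive time. With probability at least an absolute constant, it does so at a point with argument in $[-\pi/4,\pi/4]$ \cite[Proposition 3.5]{M}.
\end{enumerate}

Realize the convergence in (K1) almost surely, and let $z\in\cT^p$ not be an endpoint of any of $\alpha^1,\dots,\alpha^p$. Then $z$ lies on exactly one of these simple curves. Hence there are arbitrarily small arcs $\sigma\ni z$, subpaths $\sigma_n\to\sigma$ of $\cT_n^p$, and a disc $W$ about $z$ whose closure misses the ends of $\sigma$, such that for large $n$,
\begin{equation}\label{local}
\cT_n^p\cap W\subset\sigma_n,\quad\text{and every vertex of $\sigma_n$ has degree two in }\cT_n^p.
\end{equation}

\subsection{The Radon--Nikodym derivative}

Write $\Lambda_r$ for a lattice box of radius $r$. A related comparison, valid outside an event of small probability, appears in \cite{BL}.

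\begin{lemma}\label{rn}
There is an absolute constant $C_0$ with the following property. Let $G_1,G_2$ be finite connected multigraphs that contain $\Lambda_{2r}$ and have no other edges at the vertices of $\Lambda_{2r-1}$. Then the laws of their USTs restricted to $\Lambda_r$ have densities at most $C_0$ with respect to each other.
\end{lemma}

\begin{proof}
Consider functions $\phi$ on $\partial\Lambda_{2r}$ that vanish at one fixed vertex. Let $Z(\phi)$ be the least Dirichlet energy of an extension to $\Lambda_{2r}$, and let $Y_i(\phi)$ be the same quantity for the remaining edges of $G_i$. For a forest $\omega\subset\Lambda_r$, define $Z_\omega$ like $Z$ after contracting $\omega$ and deleting the other edges of $\Lambda_r$. By the matrix-tree theorem and the Schur complement formula, the probability of $\omega$ in $G_i$ is
\[
b(\omega)\,\frac{\det(Z_\omega+Y_i)}{\det(Z+Y_i)},
\]
where $b(\omega)$ does not depend on $i$.

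Let $Z_-$ and $Z_+$ correspond to deleting and to contracting all edges of $\Lambda_r$. Both $Z$ and $Z_\omega$ lie between these forms. For every $Y\ge0$,
\[
\frac{\det(Z_++Y)}{\det(Z_-+Y)}\le\exp\tr\big[Z_-^{-1}(Z_+-Z_-)\big].
\]
It suffices to bound the trace, and we may assume that $r$ is large.

Let $h$ be the minimizing extension for $Z_-(\phi)$, and let $\mathcal E$ denote energy on the annulus. Take a function $\chi$ with gradient $O(1/r)$ that equals $1$ on $\Lambda_{4r/3}$ and $0$ off $\Lambda_{5r/3}$. Let $R$ be the set of endpoints of edges along which $\chi$ varies. Fix $v_0\in R$ and put $u=h-h(v_0)$. Then $h-\chi u$ is a competitor for $Z_+(\phi)$. Since $h$ is $\mathcal E$-orthogonal to $\chi u$ and to $\chi^2u$,
\[
Z_+(\phi)-Z_-(\phi)\le\mathcal E(\chi u)=\sum_{v\sim v'}u(v)u(v')(\chi(v)-\chi(v'))^2\le\frac C{r^2}\sum_{v\in R}u(v)^2.
\]
The discrete derivatives of $h$ are harmonic within distance $cr$ of $R$. By the mean value inequality they are at most $Cr^{-1}\mathcal E(h)^{1/2}$ on $R$. Thus each linear functional $\phi\mapsto u(v)$, $v\in R$, has $Z_-$-norm at most $C$. Summing the last display over a $Z_-$-orthonormal basis bounds the trace by $Cr^{-2}|R|\le C$.
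\end{proof}

Conditioning a UST on all edges outside $\Lambda_{3r}$ amounts to deleting and contracting them. The lemma therefore also applies to these conditional laws.

\section{Regularity estimates}

\subsection{Edges with two arms}

Say that an edge $e$ has \emph{arms of length $r$} if it lies on a path of the configuration whose two ends are at distance at least $r$ from $e$. For a set $O$ of at most two vertices, put $\delta_O(e)=1+\dist(e,O\cup\partial D_n)$, and write $\delta=\delta_\emptyset$.

\begin{lemma}\label{arms}
Fix a small $b>0$. Let $L_O$ be the set of edges $e$ with arms of length $b\delta_O(e)$ in $T$. Uniformly in $O$,
\[
\Prob\{e\in L_O\}\le C\delta_O(e)^{-3/4},\qquad \E|L_O|^p\le C_p\,n^{5p/4}.
\]
The same holds for $T^*$.
\end{lemma}

\begin{proof}
First consider the free UST on a box of radius $10r$ about $e$. Let $u,v$ be the ends of the edge dual to $e$. If $e$ has arms of length $r$, the path from $u$ to $v$ in the wired dual tree leaves $B(e,r-1)$. So the branch from one of $u,v$ leaves this disc before meeting the branch from the other. By Wilson's algorithm and (K4), this has probability at most $Cr^{-3/4}$. Lemma~\ref{rn} gives the same bound in $G$ or $G^*$, conditionally on all edges at distance more than $5r$ from $e$.

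Applying this in disjoint boxes, we get
\[
\Prob\{e_1,\dots,e_p\in L_O\}\le C_p\prod_{i}\Big(\delta_O(e_i)^{-3/4}+\sum_{j\ne i}M(e_i,e_j)\Big),
\]
where $M(e,e')=(1+|e-e'|)^{-3/4}$. At most $Cnd$ edges have $\delta_O\le d$, so $\sum_e\delta_O(e)^{-3/4}\le Cn^{5/4}$. The row sums and the Hilbert--Schmidt norm of $M$ are also at most $Cn^{5/4}$.

Expand the product. In each term, every index points to another index or to the boundary. Sum out indices to which nothing points, one at a time, at a cost of $Cn^{5/4}$ each. What remains is a union of cycles, and a cycle of length $l\ge2$ contributes $\tr M^l\le(Cn^{5/4})^l$.
\end{proof}

\subsection{Good tiles}

Let $r$ be a power of two. A \emph{tile} is a square $Q=[0,r]^2+rv$ with $v\in\Z^2$. Its \emph{ring} consists of its cells that touch $\partial Q$. Its edges are the dual edges in $Q$ not lying on $\partial Q$, together with the primal edges crossing them. The \emph{skeleton} of an acyclic dual configuration in $Q$ is the union of its paths that join two points of $\partial Q$.

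Fix an integer $j$. Let $S$ be a closed square in the interior of $Q$ with corners in $2^{-j}r\Z^2$. We say that $S$ is \emph{traversed} by a path $\sigma$ of the skeleton if:
\begin{itemize}
\item $\sigma$ contains every vertex of the skeleton in $S$, and all its vertices have degree two in the skeleton;
\item the ends of $\sigma$ lie on $\partial S$, at distance at least $2^{-j}r$ from each other and from the corners of $S$.
\end{itemize}
Such a path is unique. Call $Q$ \emph{good} if every path of $T^*$ in the concentric square $3Q$ from $\partial Q$ to $\partial(3Q)$ has at least $2^{-j}r^{5/4}$ edges and contains a path traversing a square in one of the nine tiles of $3Q$.

\begin{lemma}\label{good}
For each $\ee_0>0$ there are $j$ and $r_1$ such that the following holds for $r\ge r_1$. For the wired UST in the disc of radius $20r$ concentric with $Q$, the tile $Q$ is good with probability at least $1-\ee_0$.
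\end{lemma}

The proof is in Section~\ref{s:good}. Now let $D'\Subset D$ and $0<\theta<\dist(D',\partial D)$. Call a path \emph{long} if it lies in $nD'$ and has diameter at least $\theta n$. Let $L_{\min}$ be the least number of edges in a long path of $T^*$.

\begin{lemma}\label{peierls}
For suitable absolute $j$ and $r_1$, and $r_1\le r\le\theta n/100$, the following holds outside an event $B_r$ of probability at most $Ce^{-cn/r}$: every long path of $T^*$ meets at least $cn/r$ good tiles. Moreover, $n^{5/4}/L_{\min}$ has bounded moments of all orders.
\end{lemma}

\begin{proof}
A long path meets a connected family of $M=\lfloor\theta n/2r\rfloor$ tiles. There are at most $C(n/r)^2C_1^M$ such families, with $C_1$ absolute. If half the tiles of a family are bad, then at least $M/400$ of the bad tiles have the same position modulo $14r$. By Lemmas~\ref{rn} and~\ref{good}, any $m$ given tiles spaced in this way are all bad with probability at most $(C_0\ee_0)^m$. A union bound, with $\ee_0$ small, proves the first claim.

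Off $B_r$ we get $L_{\min}\ge c(n/r)r^{5/4}$, that is, $n^{5/4}/L_{\min}\le C(n/r)^{1/4}$. Also $L_{\min}\ge\theta n$ always. Varying $r$ gives the second claim.
\end{proof}

\section{Coupling: proofs of Propositions~\ref{coupling} and~\ref{labels}}

\subsection{Length is determined by shape}

\begin{proof}[Proof of Proposition~\ref{coupling}]
We scale all lattice objects by $1/n$. Fix a small square $\Lambda$ with $2\Lambda\subset D\setminus\Pi$, and $\xi>0$. It is enough to prove the conclusions inside $\frac12\Lambda$ with probability at least $1-2\xi$.

Let $T_n'$ be the wired UST in a disc containing $3\Lambda$, on the same lattice as $\omega_n$. Let $R_n$ be the density of the law of $\omega_n|_\Lambda$ with respect to that of $T'_n|_\Lambda$. By \eqref{ac}, Lemma~\ref{rn} and Markov's inequality, there is $M$ such that $\Prob\{R_n(\omega_n)>M\}\le\xi$.

Let $E$ be an event of probability $1/M$ independent of $(\omega_n,\Gamma_n,h_n)$. On $E\cap\{R_n\le M\}$, set $T'_n|_\Lambda=\omega_n|_\Lambda$. The mass so assigned to each configuration is at most its probability under $T_n'$, so this extends to a coupling.

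Choose the points $w^i$ outside $\cQ$. By (K2), choose $p$ so that, except with probability $\xi/M$, the components of $T_n'\setminus\cT_n^p$ have diameter less than a tenth of the side of $\Lambda$. Let $E'_n$ be the event that this holds and that $E\cap\{R_n\le M\}$ occurs. Pass to a subsequence along which all these objects, the indicators of $E$ and $E'_n$, and the measures in (K3) converge jointly. Realize the convergence almost surely, and work on the limit $E'$ of $E_n'$.

Because of the colouring, $\Gamma_n$ has no vertex of degree one in $\Lambda$. Therefore
\[
\Gamma_n\cap\tfrac34\Lambda\subset\cT_n^p.
\]
Otherwise we could follow $\Gamma_n$ away from $\cT_n^p$ forever inside a finite tree. It follows that in $\frac12\Lambda$ the set $\Gamma$ is contained in $\cT^p$, so it misses $\cQ$. Also $\mu_{ij}\le c_*\sum_{l\le p}\cM_{\beta^l}$ there. Near a point outside $\Gamma$ the colouring is eventually constant, so $J_{ij}\subset\Gamma$.

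Let $z\in\cT^p\cap\frac12\Lambda$ not be an endpoint of $\alpha^1,\dots,\alpha^p$, and take $\sigma_n,\sigma,W$ as in \eqref{local}. For large $n$ there are two possibilities. Either $\Gamma_n$ misses $W$, or it contains $\sigma_n$ and agrees with it in $W$. In the second case the only colours in $W$ are those on the two sides of $\sigma_n$.

The arc $\sigma$ is part of a Jordan curve. Hence, arbitrarily near any point of $\sigma\cap W$, there are $w,w'\in\cQ$ joined by a path in $W$ having odd intersection number with $\sigma$, and so with $\sigma_n$ for large $n$. Their colours differ exactly in the second case. As these colours converge, the case and the pair of colours $\{i,j\}$ are eventually constant. In the first case $\Gamma$ misses $W$. In the second, $\Gamma=J_{ij}=\sigma$ in $W$, and (K3) gives $\mu_{ij}=c_*\cM_\sigma$ there.

The finitely many endpoints contribute neither to $\mu_{ij}$ nor to the content of $J_{ij}$, since the $\cM_{\beta^l}$ have no atoms. They are not isolated in $\Gamma$, since every vertex of $\Gamma_n\cap\frac12\Lambda$ is joined to $\partial\Lambda$ in $\Gamma_n$. This proves (i) and (ii) in $\frac12\Lambda$ on $E'$.

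Finally, $\Prob(E\setminus E')\le2\xi/M$, and $(h,\Gamma,(\mu_{ij}))$ is independent of $E$. So the conclusions hold with probability at least $1-2\xi$.
\end{proof}

\subsection{Cutting the free tree}

\begin{proof}[Proof of Proposition~\ref{labels}]
Let $\gamma_n$ be the path in $T$ between the cells of $nz_s$ and $nz_{s'}$, and put
\[
d^n_{ss'}=n^{-5/4}\sum_{e\in\gamma_n}g(e/n).
\]
We first show that these variables converge jointly in law. By Lemma~\ref{arms}, with $O$ the two ends of $\gamma_n$, they have uniformly bounded moments.

Close $\gamma_n$ to a loop with a deterministic arc $\Pi_n$, where $\Pi_n/n$ converges uniformly to a piecewise smooth arc $\Pi\subset D$. Colour points by the parity of the winding number of this loop. Choose $\cQ$ to avoid these arcs for all pairs $s,s'$. For $w\in\cQ$, let $\beta^w_n$ be the branch of $T^*$ from the vertex nearest $nw$. By (K1) these branches converge jointly to curves $\beta^w$.

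The path $\gamma_n$ does not meet $\beta_n^w$. So the winding number about $nw$ does not change if we replace $\gamma_n$ by any other path in $D_n\setminus\beta_n^w$ with the same ends. Almost surely $D\setminus\beta^w$ is connected and contains $z_s,z_{s'}$. A path joining these points in $D\setminus\beta^w$, adjusted at its ends, serves for all large $n$. Hence the colour of $w$ converges to a function of $\beta^w$ and $\Pi$. This function is invariant under conformal maps.

By the first estimate of Lemma~\ref{arms}, subsequential limits of the normalized counting measure on $\gamma_n$ do not charge $\Pi$. Proposition~\ref{coupling}, with $\omega_n=T$, now shows that in every subsequential limit
\[
d_{ss'}=c_*\int_{D\setminus\Pi}g\,d\cM_J,
\]
where $J$ is the common boundary of the two colour classes. The right side is a function of $(\beta^w)$. So the $d^n_{ss'}$ converge jointly in law. Under a conformal map $f$, content is multiplied locally by $|f'|^{5/4}$. By (K1), the law of $(d_{ss'})$ is therefore the same for $(\tilde D,\tilde g,f(z))$ as for $(D,(\tilde g\circ f)|f'|^{5/4},z)$.

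Removing an edge of $T$ splits $\{1,\dots,p\}$ into two sets. The total weight of the edges inducing a given nontrivial split $B=\{I,I^c\}$ is, by Buneman's formula \cite{Bu},
\[
b_B(d^n)=\tfrac12\Big[\min_{s,s'\in I,\ u,u'\notin I}\big(d^n_{su}+d^n_{s'u'}-d^n_{ss'}-d^n_{uu'}\big)\Big]_+ .
\]
A labelled forest with a completion is the same thing as a spanning tree with $k-1$ removed edges and a labelling. The prescribed labels occur exactly when the removed edges induce distinct nontrivial splits whose common refinement is the partition given by $\ell$. The labelling is then forced. Summing over these families of splits,
\begin{equation}\label{splits}
\nu_n\big(\kappa_g;\ nz_s\in V_{\ell_s}\ \forall s\big)=\E\sum_{\{B_1,\dots,B_{k-1}\}}\prod_{i=1}^{k-1}b_{B_i}(d^n).
\end{equation}
The sum is a continuous function of $d^n$ of polynomial growth, and all the claims follow.
\end{proof}

\section{Resampling: proof of Proposition~\ref{fourier}}

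\subsection{One tile}

Consider the primal forests in a tile $Q$ all of whose components meet the ring. The \emph{pattern} of such a forest is the partition of the ring into its components. The dual configuration is acyclic and joins every interior lattice point to $\partial Q$. The primal components are the faces of the skeleton.

Take such a forest uniformly with a given pattern. Condition on a square $S$ being traversed, by $\sigma$ say. Condition also on the set $K$ obtained from the skeleton by removing the edges and inner vertices of $\sigma$. Let $\mathsf a$ be the number of cells in the face to the left of $\sigma$. We keep $j$ from Lemma~\ref{peierls} and enlarge $r_1$ as needed.

\begin{lemma}\label{tile}
Under this conditional law, $|\E e^{i\phi\mathsf a}|\le1-c$ in each of the following cases:
\begin{enumerate}[(i)]
\item $r\ge r_1$ and $1/(4k)\le r^2|\phi|\le1$;
\item $r=r_1$ and $1/(kr_1^2)\le|\phi|\le\pi$.
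\end{enumerate}
\end{lemma}

\begin{proof}
Let $y,y'$ be the ends of $\sigma$, and let $U$ be the set of interior lattice points of $Q$ not in $K$. Replacing $\sigma$ by any self-avoiding path from $y$ to $y'$ through $U$ preserves the pattern, the set $K$, and the fact that $S$ is traversed. The number of configurations with skeleton $K\cup\sigma$ is the determinant of the Dirichlet Laplacian $\Delta_{U\setminus\sigma}$. Removing the inner vertices $v_1,v_2,\dots$ of $\sigma$ in order gives
\begin{equation}\label{det}
\frac{\det\Delta_{U\setminus\sigma}}{\det\Delta_U}=\prod_i\tfrac14\,G_{U\setminus\{v_1,\dots,v_{i-1}\}}(v_i,v_i),
\end{equation}
where $G_U$ is the random walk Green's function. Thus $\sigma$ is the loop-erasure of a random walk from $y$ to $y'$ in $U$.

Let $S'$ be the concentric square inside $S$ at distance $2^{-j-2}r$ from $\partial S$. Define polygonal paths $\pi_+$ and $\pi_-$ that go perpendicularly from $y$ to $\partial S'$, follow $\partial S'$ clockwise and counterclockwise respectively, and go perpendicularly to $y'$. The area between them is at least $4^{-j}r^2$. Put $s=c_14^{-j}r$ with $c_1$ a small constant.

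We claim that for either sign, the walk stays within $2s$ of $\pi_\pm$ with probability at least $c$. Cut it at its first exit from $B(y,s)$ and its last entrance to $B(y',s)$. The total mass of walks is
\[
\sum_{u,v}p_y(u)\,G_U(u,v)\,p_{y'}(v),
\]
where $p_y(u)$ is the mass of walks from $y$ in $U$ that first leave $B(y,s)$ at $u$. Here $|u-v|\ge cr$, so $G_U(u,v)\le G_Q(u,v)\le C$.

The interior of $S$ does not meet $K$. By (K5), a fixed fraction of each of $p_y$ and $p_{y'}$ lies within angle $\pi/4$ of the inward normal. For such $u,v$, the walks from $u$ to $v$ that stay in the interior of $S$ and within $2s$ of $\pi_\pm$ have mass at least $c$, by the invariance principle and Harnack's inequality. This proves the claim.

On this event the loop formed by $\sigma$ and $\pi_\pm$ has winding number zero outside the $2s$-neighbourhood of $\pi_\pm$. So $\mathsf a$ is within $Csr$ of its value for $\pi_\pm$. For small $c_1$, two independent copies of $\mathsf a$ therefore differ by at least $cr^2$ with probability at least $c$. They never differ by more than $r^2$. This proves (i).

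For (ii), every admissible path has probability at least $c(r_1)$. Pushing one edge of $\pi_+$ across a cell of $S'$ gives two admissible paths whose values of $\mathsf a$ differ by one.
\end{proof}

\subsection{Long boundaries}

Choose $\eta>0$ so that, for large $n$, every connected set of $\ee N$ cells has diameter at least $4\eta n$ and has a cell at distance at least $2\eta n$ from $n\partial D$. Choose an axis-parallel Jordan polygon $D'\Subset D$ containing all points of $D$ at distance at least $\eta/2$ from $\partial D$. For a small $\theta$ chosen below, let $r_0$ be the largest power of two not exceeding $\theta n/100$.

Let $H$ be the event that every district contains two ring cells of tiles of side $r_0$ that are at distance at least $\eta n$ from each other, one of them at distance at least $\eta n$ from $n\partial D$. Then $H\supset\{\min_iA_i\ge\ee N\}$.

Let $F\in H$, and let $I$ be a nonempty proper set of labels. Every district has a connected subset of $nD'$ of diameter at least $\eta n/3$. Choose one such subset with label in $I$ and one with label outside $I$. Inside $nD'$ they are separated by the edges between $I$ and $I^c$. A minimal separating set of these edges is dual to a loop or a crosscut of the polygon. Since both of its sides are large, its diameter is at least $c(\eta,D')n$. We fix $\theta$ so small that this is at least $20k\theta n$. Taking a subpath, we obtain:
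\begin{equation}\label{long}
\parbox{0.85\textwidth}{after any $k-1$ edges are removed, the boundary between $I$ and $I^c$ still contains a long path at distance at least $\theta n$ from $\Lambda$.}
\end{equation}

We now pass from forests to trees, by a variant of the counting in \cite{CPT}. Let $\kappa^\Lambda(F)$ be the number of completions of $F$ to a spanning tree by edges outside $\Lambda$. Write $F\prec T$ if $F\in H$ and $T$ is such a completion. For $\Phi\ge0$,
\[
\nu_n(\Phi;H)=\E\sum_{F\prec T}\frac{\Phi(F)}{\kappa^\Lambda(F)}.
\]
If $F\prec T$, then by \eqref{long} at least $L_{\min}$ edges outside $\Lambda$ join $I$ to $I^c$, for every $I$. So the pairs of districts joined by at least $L_{\min}/k^2$ such edges form a connected graph, and $\kappa^\Lambda(F)\ge(L_{\min}/k^2)^{k-1}$. Each edge of $T\setminus F$ belongs to the set $L_\emptyset$ of Lemma~\ref{arms}, if $b$ is small in terms of $\eta$. Hence
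\begin{equation}\label{totree}
\nu_n(\Phi;H)\le C\,\E\Big[Y\max_{F\prec T}\Phi(F)\Big],\qquad Y=\big(|L_\emptyset|/L_{\min}\big)^{k-1}.
\end{equation}
By Lemmas~\ref{arms} and~\ref{peierls}, $Y$ has bounded moments of all orders.

\subsection{The Fourier estimate}

Let $\|t\|$ be the largest distance modulo $2\pi$ between two coordinates of $t$. Then $\|t\|\asymp|t|$. If $\|t\|<r_0^{-2}$, the proposition follows from \eqref{totree} and the Cauchy--Schwarz inequality. Otherwise let $r$ be the largest power of two with $r^2\|t\|\le1$, or $r=r_1$ if that is larger. Then $r\le r_0$ and $n/r\ge cn\sqrt{|t|}$. By the triangle inequality there is a nonempty proper set $I$ such that $t_i$ and $t_{i'}$ are at distance at least $\|t\|/k$ modulo $2\pi$ whenever $i\in I$ and $i'\notin I$.

Call a tile of side $r$ \emph{active} if it lies in $D_n$ and avoids $\Lambda$ and the cells in $\cL$. On $H$ no district fits inside a tile, so every component of $F$ in an active tile meets the ring. Declare two forests in $H$ equivalent if they have
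\begin{itemize}
\item the same edges apart from those of active tiles,
\item the same pattern in each active tile, and
\item the same labels at all cells other than the non-ring cells of active tiles.
\end{itemize}
Changing the forest in an active tile without changing its pattern produces another labelled forest. It lies in $H$, because ring cells at scale $r_0$ are ring cells at scale $r$. So within a class the active tiles are independent, and each is uniform given its pattern. The events $\cL$ and $\{F|_\Lambda\in\cB\}$ are unions of classes. On a class, $t\cdot A$ is a constant plus a sum of terms $\Theta_Q$, each depending on one active tile.

Call an active tile \emph{useful} if it has a square traversed by a path that separates a district in $I$ from a district outside $I$. When this path is resampled, $\Theta_Q$ is a constant plus $(t_i-t_{i'})\mathsf a$, where $i,i'$ are the two labels. The number of possible squares depends only on $j$. Applying Lemma~\ref{tile} to the square most likely to make $Q$ useful, we get
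\[
\big|\E[e^{i\Theta_Q}\mid\text{class}]\big|\le1-c\,\Prob\{Q\text{ useful}\mid\text{class}\}.
\]
Let $u(F)$ be the number of useful tiles. By independence, the product of the right sides over $Q$ equals $\E[(1-c)^{u(F)}\mid\text{class}]$. Therefore
\begin{equation}\label{useful}
\big|\nu_n(e^{it\cdot A};H,\cL,F|_\Lambda\in\cB)\big|\le\nu_n\big((1-c)^{u(F)};H,F|_\Lambda\in\cB\big).
\end{equation}

Suppose that $F\prec T$ and that $B_r$ does not occur. Then $F|_\Lambda=T|_\Lambda$. By \eqref{long}, $T^*$ has a long path, away from $\Lambda$, that runs between $I$ and $I^c$. It meets at least $cn/r$ good tiles, and next to each of them it traverses a square in some tile. That tile is useful unless it meets a cell of $\cL$ or an edge of $T\setminus F$. Thus $u(F)\ge cn/r-C$. By \eqref{totree} and H\"older's inequality, \eqref{useful} is at most
\[
C\,\E\big[Y(e^{-cn/r}+1_{B_r});\,T|_\Lambda\in\cB\big]\le C\,\Prob\{T|_\Lambda\in\cB\}^{1/2}e^{-c'n/r}.
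\]
This proves Proposition~\ref{fourier}.\qed

\section{Proof of Theorem~\ref{main}}\label{s:main}

Fix a countable dense set $\cQ\subset D$. We record with each state the labels $h(w)$ of the points $w\in\cQ$.

\subsection{Subsequential limits}

\begin{lemma}\label{tight}
Consider probability measures on labelled forests, carried by $\{\min_iA_i\ge\ee N\}$, under which $F$ satisfies \eqref{ac} for all squares of side at most some $\theta>0$, including those meeting $\partial D$. Then $(X,h)$ is tight, and $n^{-5/4}|\Gamma|$ has bounded moments. In every subsequential limit, (b) holds, $X$ and $h$ determine each other, and $\kappa_g>0$ whenever $g$ is positive on a sufficiently large (random) compact subset of $D$.
\end{lemma}

\begin{proof}
Cover $\overline D$ by finitely many squares $\frac12\Lambda$, with $\Lambda$ of side $\theta$. The graph $\Gamma$ has no small cycles and no vertices of degree one off $\partial D_n$. So each of its edges $e$ has arms of length $b\delta(e)$ in $F^*$. For small $b$, the number of edges in $\frac n2\Lambda$ with such arms is a function of $F|_{n\Lambda}$.

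By \eqref{ac} and Lemma~\ref{arms}, the tail of $n^{-5/4}|\Gamma|$ decays faster than any power. In $T^*$, the expected number of such edges with $\delta(e)\le\xi n$ is at most $C\xi^{1/4}n^{5/4}$. So \eqref{ac} also shows that no mass accumulates on $\partial D$.

Pass to a subsequence along which $(h,\Gamma/n,(\mu_{ij}))$ converges, and apply Proposition~\ref{coupling} with $\omega_n=F^*$ and $\Pi=\emptyset$. Off the null set $\Gamma$ the labels converge locally uniformly. Hence the indicators converge in $L^1$ to those of open sets $V_i$, and $\partial V_i\cap\partial V_j=J_{ij}$ in $D$. This gives (b) and shows that $X$ and $h$ determine each other.

For a nonempty proper set $I$ of labels, the union of the $J_{ij}$ with $i\in I$, $j\notin I$ separates $D$, so it is uncountable. By Proposition~\ref{coupling}(ii), one of the corresponding $\mu_{ij}$ is nonzero. The last claim follows.
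\end{proof}

By Proposition~\ref{fourier} with $t=0$, the measures $\psi\nu_n$ have bounded mass. After normalization they satisfy the hypotheses of the lemma along any subsequence where the mass stays bounded below. A diagonal argument gives subsequential limits $\nu$ in the sense of (a), and each of them satisfies (b).

\subsection{Uniqueness and conformal invariance}

Let $\lambda$ be any probability measure on $D$ that has a density, and put $x_i^\lambda=\lambda(V_i)$. This is a continuous function of the state, and it is small when the area of $V_i$ is small. Let $\cL$ prescribe labels $\ell$ at finitely many points $z$ of $\cQ$. For $p_1,\dots,p_k\ge1$, Proposition~\ref{labels} and dominated convergence give
\begin{equation}\label{moments}
\lim_{n\to\infty}\nu_n\Big(\kappa_g\prod_i(x_i^\lambda)^{p_i};\cL\Big)=\int m_D\big(g;(z,u),(\ell,\ell')\big)\,\lambda^{\otimes\sum p_i}(du),
\end{equation}
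where $\ell'$ contains $p_i$ copies of the label $i$.

For a cutoff $\psi$, approximate $\psi(x)/\prod_ix_i$ uniformly by polynomials on $[0,1]^k$. The variables $\kappa_g$ are uniformly integrable by Lemma~\ref{tight}. So the numbers \eqref{moments} determine $\nu(\kappa_g\psi(x^\lambda);\cL)$ for every $\cL$. They therefore determine the finite measure $\kappa_g\psi(x^\lambda)\nu$ on colourings of $\cQ$. The factor $\kappa_g\psi(x^\lambda)$ is a function of the colouring, and it is eventually positive as $g$ and $\psi$ increase to $1$. Hence \eqref{moments} determines $\nu$. This proves (a) and (b).

Now let $f:D\to\tilde D$ be conformal. Use the data $f(\cQ)$, $f_*\lambda$ and $\tilde g$ in $\tilde D$, and $g=(\tilde g\circ f)|f'|^{5/4}$ in $D$. By Proposition~\ref{labels}, the numbers \eqref{moments} are the same in the two domains. By (b) and the covariance of content, $\kappa_g(V)=\kappa_{\tilde g}(f(V))$. The same argument gives (c).

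\subsection{Exact sizes}

For $\min_ia_i\ge\ee N$, Fourier inversion gives
\begin{multline*}
N^{k-1}\nu_n\{A=a,\ \cL,\ F|_\Lambda\in\cB\}\\
=\frac1{(2\pi)^{k-1}}\int_{[-\pi N,\pi N]^{k-1}}e^{-iu\cdot a/N}\,\nu_n\big(e^{iu\cdot A/N};H,\cL,F|_\Lambda\in\cB\big)\,du.
\end{multline*}
By Proposition~\ref{fourier}, the integrand is at most $C\Prob\{T|_\Lambda\in\cB\}^{1/2}e^{-c\sqrt{|u|}}$ in modulus. One consequence is
\begin{equation}\label{dom}
N^{k-1}\nu_n\{A=a,\ F|_\Lambda\in\cB\}\le C\,\Prob\{T|_\Lambda\in\cB\}^{1/2}.
\end{equation}
Another is that $N^{k-1}\nu_n\{A=a,\cL\}$ is the value at $a/N$ of a function whose derivatives of every order are bounded uniformly in $n$. By (a), any limit of these functions is a density for $x(X)$ under $\nu_D(\,\cdot\,;\cL)$ on $\{\min_ix_i>\ee\}$. Hence there is a smooth $\rho_\cL$ on $\Sigma$ such that
\begin{equation}\label{llt}
N^{k-1}\nu_n\{A=a_n,\ \cL\}\to\rho_\cL(x)\qquad\text{whenever }a_n/N\to x\in\Sigma.
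\end{equation}
Let $\rho$ correspond to the trivial event $\cL$.

\begin{lemma}
The function $\rho$ is positive on $\Sigma$.
\end{lemma}

\begin{proof}
Let $f$ map a rectangle $R=(0,l)\times(0,1)$ conformally onto $D$, taking the top, right and bottom sides into one analytic arc. Let $\lambda$ be the pullback of normalized area. By reflection, its density is Lipschitz away from the two vertical sides.

Given $x\in\Sigma$, put $y_i=x_1+\dots+x_i$ for $i<k$, and define $s_i$ by $\lambda((0,s_i)\times(0,1))=y_i$. Choose $\xi>0$ so that the intervals $[s_i-3\xi,s_i+3\xi]$ are disjoint and contained in $(0,l)$.

Work in the lattice approximation of $R$. For integers $u_i$ with $|u_i-s_in|\le2\xi n$, let $S_i$ be the vertical strip of width $\lfloor\xi n\rfloor$ with left side at $u_i$. Let $\sigma_i$ be a self-avoiding dual path from the bottom to the top of $S_i$. By duality, the $\nu_n$-mass of the forests with boundaries $\sigma_1,\dots,\sigma_{k-1}$, labelled from left to right, is
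\[
\det\Delta_{U\setminus\bigcup_i\sigma_i}/\det\Delta_U,
\]
where $U$ is the set of interior lattice points. By \eqref{det} and the monotonicity of Green's functions in the domain, this is at least $\prod_i\hat P_{S_i}(\sigma_i)$. Here $\hat P_S$ is the image under loop-erasure of the random walk measure on bottom-to-top crossings of $S$. It is covariant under horizontal translations. Its total mass is at least $c(\xi)$, by the gambler's ruin estimate and Harnack's inequality.

Translate $S_i$ together with $\sigma_i$. As $u_i$ runs over its range, the $\lambda$-measure to the left of $\sigma_i/n$ passes from below $y_i-c$ to above $y_i+c$. It does so in steps of size at most $C/n$, because the density is Lipschitz. For small $\zeta>0$ and large $n$, it is therefore within $\zeta$ of $y_i$ for at least $c\zeta n$ values of $u_i$. Averaging over the $u_i$ gives
\[
\nu_n\big\{|x_1^\lambda+\dots+x_i^\lambda-y_i|\le\zeta\text{ for all }i<k\big\}\ge c\,\zeta^{k-1}.
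\]
The event is closed, so the bound passes to $\nu_R$. By (c), the integral of $\rho$ over the corresponding neighbourhood of $x$ is at least $c\zeta^{k-1}$. Letting $\zeta\to0$ gives $\rho(x)>0$.
\end{proof}

We can now prove (d). By \eqref{dom} and the positivity of $\rho$, the measures $\nu_n^{a_n}$ satisfy the hypotheses of Lemma~\ref{tight}. By \eqref{llt}, the law of the colouring converges to a limit depending only on $x$. In every subsequential limit the colouring determines the state. Hence $\nu_n^{a_n}$ converges to a measure $\nu_D^x$, and the moment bounds give the convergence of moments. Since this holds for every sequence $a_n$, the limit is continuous in $x$ and the convergence is locally uniform. Summing over $a$ gives $\nu_D=\int\nu_D^x\rho(x)\,dx$.\qed

\begin{proof}[Proof of Corollary~\ref{cor}]
A tree has at most one cut into $k$ trees of equal size: the removed edges must be exactly those whose two sides have sizes divisible by $N/k$. So with $a=Nx$, the probability that such a cut exists is
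\[
\frac1{k!}\,n^{5(k-1)/4}\,\nu_n\{A=a\}\,\nu_n^a(\kappa_1).
\]
The conditional law of the labelled forest is $\kappa_1\nu_n^a/\nu_n^a(\kappa_1)$. The function $\kappa_1$ is continuous. By Lemma~\ref{tight} it is uniformly integrable, and positive in the limit. Apply (d) and use $N\sim n^2\operatorname{area}(D)$.
\end{proof}

\section{Proof of Lemma~\ref{good}}\label{s:good}

Scale by $1/r$, so that the tiles are unit squares. Choose the points $w^i$ to be non-dyadic, and realize the convergence in (K1) and (K3) almost surely as $r\to\infty$. We may assume $\ee_0\le1/10$.

For each $l\ge1$, let $p_l$ be given by (K2) with $\xi=\ee_02^{-l-1}$, valid for $r\ge r(l)$. Let $E_r$ be the event that the conclusion of (K2) holds for all $l$ with $r(l)\le r$. Then $\Prob(E_r)\ge1-\ee_0/2$. Goodness becomes easier as $j$ increases. So it suffices to show that almost surely there is $j$ such that $Q$ is good for all large $r$ for which $E_r$ occurs.

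Suppose not. Then there are $r_j\ge2^j$ for which $E_{r_j}$ occurs, and paths $\gamma_j$ from $\partial Q$ to $\partial(3Q)$ that violate the definition with parameter $j$. Pass to a subsequence along which $\gamma_j$ has a Hausdorff limit $\gamma$.

Apart from two end pieces of diameter at most $1/10$, the path $\gamma_j$ lies in two of the first $p_1$ branches. Hence $\gamma$ contains a nontrivial subarc of a limiting branch. This subarc contains no line segment. We can therefore choose a point $z$ on it that is interior to a tile $Q'$ and is not an endpoint of any $\alpha^i$.

Let $d=\dist(z,\partial Q')$, and choose $l$ with $2^{-l}<d/4$. Every vertex of the skeleton of $Q'$ is joined to $\partial Q'$ in two directions. So for large $j$, the part of the skeleton in $B(z,d/2)$ lies in the union of the first $p_l$ branches. The ends of $\gamma_j$ lie on tile boundaries, so its part in the interior of $Q'$ belongs to the skeleton.

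Take $\sigma_j\to\sigma$ and $W$ as in \eqref{local}, with $p=p_l$ and all sets inside $B(z,d/2)$. For large $j$ the path $\gamma_j$ meets $W$, and hence contains $\sigma_j$. By (K3), $\gamma_j$ then has at least $cr_j^{5/4}$ edges, with $c>0$ independent of $j$.

Finally, fix a square $S\subset W$ with dyadic corners and with $z$ in its interior. The first and last vertices of $\sigma_j$ in $S$ lie on $\partial S$. Their limit points lie on the simple arc $\sigma$, on opposite sides of $z$, and so are distinct. They are not corners of $S$, because the branches miss all dyadic points. Thus for large $j$, a subpath of $\gamma_j$ traverses $S$. Both requirements of goodness hold for $\gamma_j$, which is a contradiction.\qed

\end{document}
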